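# Exact large deviation rates at speed n² for non-Gaussian Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the whole left tail of the largest eigenvalue, at speed n², for Wigner matrices with any symmetric log-concave entry law. More generally, we compute the cost of every convex trace constraint. For symmetric bounded entries, including random signs, we find the exact rate for all small smooth deviations of the spectrum. One explicit functional governs both cases.

## 1. Introduction

Let $P$ be a symmetric law on $\mathbb R$ with variance 1. Let $X$ be a symmetric $n\times n$ matrix with zero diagonal and independent entries $x_{ij}\sim P$, $i<j$. Put $H=X/\sqrt n$. Its empirical spectral measure $L_H$ converges to the semicircle law $\sigma$ on $[-2,2]$. Events that move the bulk of the spectrum, such as $\{\lambda_{\max}\le r\}$ with $r<2$, typically have probability $e^{-\Theta(n^2)}$. The problem is to find the constant in the exponent.

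### Previous results

- For Gaussian matrices, Ben Arous and Guionnet [5] proved a large deviation principle (LDP) for $L_H$ at speed $n^2$. Dean and Majumdar [10] computed the left tail of $\lambda_{\max}$, and Wang and Zeng [18] give a rigorous treatment for $\beta$-ensembles. These works use the explicit eigenvalue density.
- For bounded or log-Sobolev entries, Guionnet and Zeitouni [12] proved upper bounds $e^{-cn^2}$ with non-sharp $c$.
- The right tail of $\lambda_{\max}$, at speed $n$, was found for sub-Gaussian entries in [11, 3, 7]. Those rate functions are infinite below 2.
- LDPs for $L_H$ are known at slower speeds, for stretched exponential entries [6] and sparse matrices [2]. Augeri [2] notes that for dense sign matrices nothing is known about deviations of $L_H$ beyond [12].
- Physics arguments [9, 13] indicate that rectangular sign matrices with a trace potential have the free energy of a spherical model at high temperature.

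To my knowledge, no exact speed-$n^2$ rate was known for a non-Gaussian entry law, either for the left tail of $\lambda_{\max}$ or for $L_H$.

### Results

Define
$$\Lambda(a)=\log\int e^{ax^2}dP,\qquad J(s)=\sup_a\{as-\Lambda(a)\}.$$
When $\Lambda(a)<\infty$, put $P_a=e^{ax^2-\Lambda(a)}P$ and $s_a=\int x^2dP_a$. Then $J(s_a)=as_a-\Lambda(a)$.

Let $\mathcal M$ be the set of mean-zero probability measures $\nu$ with variance $s(\nu)\in(0,\infty)$. With $\Sigma(\nu)=\iint\log|x-y|\,d\nu\,d\nu$, set
$$I(\nu)=\tfrac12J(s(\nu))+\Big[\tfrac14\log s(\nu)-\tfrac18-\tfrac12\Sigma(\nu)\Big].\tag{1}$$
The bracket is dilation invariant and nonnegative, and it vanishes at semicircle laws.

**Theorem 1.** Let $P$ be symmetric and log-concave. Let $V:\mathbb R\to(-\infty,\infty]$ be convex, lower semicontinuous and finite near 0. Then
$$\lim_{n\to\infty} n^{-2}\log\mathbb E\,e^{-n\operatorname{Tr}V(H)}=-\inf_{\nu\in\mathcal M}\{\nu(V)+I(\nu)\}.$$

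There is no smallness assumption, and hard walls are allowed. So the theorem gives the lower tails of $\|H\|$ and $\lambda_{\max}(H)$, for instance for uniform or Laplace entries.

**Theorem 2.** Let $P$ be symmetric and log-concave. For $0<r\le2$, put
$$\Phi(r)=\min_{0\le t\le1/2}\Big\{\frac12J\Big(\frac{r^2(1+2t-4t^2)}{4(1-t)^2}\Big)+\frac14\log(1+2t-4t^2)+\frac{3t^2-t}{2}\Big\}.$$
Put $\Phi=0$ on $(2,\infty)$ and $\Phi=\infty$ on $(-\infty,0]$. Then for every $r$,
$$\lim n^{-2}\log\mathbb P(\lambda_{\max}(H)\le r)=-\Phi(r).$$
Suppose instead that $X$ has an independent i.i.d. symmetric diagonal $(\xi_i)$, with $u^{-2}\log\mathbb P(\xi_1>u)\to-b\in[-\infty,0]$ as $u\to\infty$. Then the limit is $-\inf_{y\ge0}\{by^2+\Phi(r+y)\}$, where $\infty\cdot0=0$.

As checks, $\Phi(r)\sim(2-r)^3/24$ as $r\uparrow2$, which matches the Tracy–Widom tail. For the GOE ($b=1/4$) and $r=0$, the formula gives the constant $\frac14\log3$ of [10].

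**Theorem 3.** Let $P$ be symmetric and supported in $[-K,K]$. There is $\varepsilon_0(K)>0$ with the following properties. Let $f\in C_c^\infty(\mathbb R)$ satisfy $\|f\|_*:=\sum_{k=1}^6\|f^{(k)}\|_{L^1}\le\varepsilon_0$.

**(a)** The functional $\nu(f)-I(\nu)$ has a unique maximizer $\mu_f\in\mathcal M$, and
$$\lim n^{-2}\log\mathbb E\,e^{n\operatorname{Tr}f(H)}=\mu_f(f)-I(\mu_f).$$

**(b)** For $\mu=\mu_f$ and the bounded-Lipschitz distance,
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\big|n^{-2}\log\mathbb P(\operatorname{dist}(L_H,\mu)<\delta)+I(\mu)\big|=0.$$
This covers every $\mu=T_\#\sigma$ of mean 0 and variance 1 with $T$ smooth and sufficiently $C^7$-close to the identity. For these $\mu$ the rate equals the GOE rate.

**(c)** If $h\in C_c^\infty(\mathbb R)$ is not a polynomial of degree at most 2 on $[-2,2]$, then for all sufficiently small $\delta>0$,
$$\lim n^{-2}\log\mathbb P\big(L_H(h)\ge\sigma(h)+\delta\big)=-\inf\{I(\nu):\nu\in\mathcal M,\ \nu(h)\ge\sigma(h)+\delta\}.$$

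Theorem 3 is local. The full LDP for sign matrices, and their left tail, remain open. Some restriction in (b) is necessary: $I(\frac12\delta_{-1}+\frac12\delta_1)=\infty$, yet Paley conference matrices show that neighbourhoods of this measure have probability at least $2^{-n^2/2}$ for infinitely many $n$.

### Method

Our argument has parallels with the work of Kim and Ramanan [15] on random projections. They use two facts. For finitely many long vectors, the orthogonality constraint acts only through a finite Gram matrix. Also, the quenched log-Laplace transform of a projection depends on the direction only through an averaged statistic. Their rate function for the frame is an entropy plus a second-moment term, and (1) has a similar form.

We work with three rows of $H$ under a tilted law. The rows interact only through $3\times3$ Gram matrices, and the projections of one row on the others are Gaussian. This yields a closed loop equation without any eigenvalue density.

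### Standard tools

A density $e^{-W}$ is *$\kappa$-strongly log-concave* if $W-\kappa|x|^2/2$ is convex. We use the following facts.

- Such a law satisfies $\operatorname{Var}\varphi\le\kappa^{-1}\mathbb E|\nabla\varphi|^2$ and $\mathbb Ee^{\varphi-\mathbb E\varphi}\le e^{\operatorname{Lip}(\varphi)^2/2\kappa}$ [16].
- If also $\mathbb E\nabla\varphi=0$, the variance bound improves by a factor 2 [8].
- Marginals of log-concave functions are log-concave (Prékopa).
- Convex 1-Lipschitz functions of independent variables in $[-K,K]$ are sub-Gaussian about their means, with a constant depending only on $K$ (Talagrand; see [16]).
- $\operatorname{Tr}V$ is convex when $V$ is. The functional $\Sigma$ is concave, and is weakly upper semicontinuous on sets of bounded variance [1].

## 2. Rows under the tilted law

In Sections 2–4, $P$ is symmetric, has any positive variance, and is bounded or strongly log-concave. For Lipschitz $f$, let $\mathbb G$ be the law of $H$ tilted by $e^{n\operatorname{Tr}f(H)}$. It is invariant under conjugation by signed permutation matrices.

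For a symmetric $d\times d$ matrix $A$ with $d<n$, define
$$A[v]=\begin{pmatrix}0&v^{\mathsf T}/\sqrt n\\ v/\sqrt n&A\end{pmatrix},\qquad q_A(dv)\propto e^{n\operatorname{Tr}f(A[v])}P^{\otimes d}(dv).$$
The law $q_A$ is even. Under $\mathbb G$, a row of $X$ given the complementary minor $A$ of $H$ has law $q_A$. Our only structural hypothesis is the following.

**(R)** There are $\tau\ge0$ and $\kappa>0$ such that $q_A*N(0,\tau\,\mathrm{Id})$ is $\kappa$-strongly log-concave for all $n,d,A$.

By Jensen's inequality, (R) gives
$$q_A(e^{\langle u,v\rangle})\le e^{|u|^2/2\kappa},\qquad \operatorname{Var}_{q_A}(v^{\mathsf T}Bv)\le4\kappa^{-2}\|B\|_{\rm HS}^2.\tag{2}$$
In particular, all moments of $|v|/\sqrt n$ are bounded.

Apply the first bound conditionally to rows $n,n-1,\dots,2$ in turn. This gives $\mathbb G(\exp\sum_{j<i}u_{ij}x_{ij})\le\exp(\sum u_{ij}^2/2\kappa)$. A union bound over a net of the sphere then gives $M=M(\kappa)$ with
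$$\mathbb G(\|H\|\le M)\to1.\tag{3}$$

The next lemma is our quenched projection statement. A related theorem for isotropic log-concave vectors appears in [14].

**Lemma 4.** Assume (R). Let $v_1,v_2,v_3$ be independent with law $q_A$, and let $B_{ij}$ be real symmetric matrices with norms bounded in $n$. Then $Z=n^{-1/2}\sum_{i<j}v_i^{\mathsf T}B_{ij}v_j$ satisfies $\mathbb Ee^{iZ}-e^{-\operatorname{Var}(Z)/2}\to0$.

*Proof.* First let $\tau=0$. Put $\psi(u)=\log\mathbb Ee^{\langle u,v_1\rangle}$, $C_1=\operatorname{Cov}(v_1)$, and $\chi(u)=\psi(u)-\frac12u^{\mathsf T}C_1u$.

The law tilted by $e^{\langle u,v\rangle}$ is still $\kappa$-strongly log-concave. Let $\bar v$ be the centred vector under this law. Then
$$|\nabla^3\psi(u)[e,B]|=|\operatorname{Cov}(\langle e,\bar v\rangle,\bar v^{\mathsf T}B\bar v)|\le2\kappa^{-3/2}|e|\,\|B\|_{\rm HS}.$$
Hence $\|\nabla^2\chi(u)\|_{\rm HS}\le C|u|$.

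The vector $\theta=n^{-1/2}(B_{12}v_2+B_{13}v_3)$ is symmetric, has Poincaré constant $O(1/n)$, and satisfies $\mathbb E|\theta|^2=O(1)$. Since $\nabla\chi$ is odd, $\mathbb E\nabla\chi(t\theta)=0$. So, uniformly for bounded $t$,
$$\mathbb E|\nabla\chi(t\theta)|^2\le\frac Cn\,\mathbb E\|\nabla^2\chi(t\theta)\|_{\rm HS}^2=O(1/n).$$
Integrating in $t$ gives $\mathbb E|\chi(t\theta)|=O(n^{-1/2})$. Also $\operatorname{Var}(\theta^{\mathsf T}C_1\theta)=O(1/n)$.

With $\alpha_n=\operatorname{Var}\langle\theta,v_1\rangle$, we get $\psi(t\theta)-t^2\alpha_n/2\to0$ in probability for every $t$. Convergence of Laplace transforms, applied along almost surely convergent subsequences, gives
$$\mathbb E[e^{i\langle\theta,v_1\rangle}\mid v_2,v_3]-e^{-\alpha_n/2}\to0\quad\text{in probability}.$$
Repeat the argument for $n^{-1/2}v_2^{\mathsf T}B_{23}v_3$. The terms of $Z$ are uncorrelated, so the case $\tau=0$ follows.

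For $\tau>0$, write $v=(v_1,v_2,v_3)$ and $Z(v)=n^{-1/2}v^{\mathsf T}\mathbf Bv$, with $\mathbf B$ symmetric and traceless. For an independent standard Gaussian vector $g$,
$$Z(v+\sqrt\tau g)=Z(v)+\langle u,g\rangle+\tau Z(g),\qquad u=2(\tau/n)^{1/2}\mathbf Bv.$$
The three terms are uncorrelated. The bound (2) also holds for the product law, so $\operatorname{Var}|u|^2\to0$. Diagonalizing $\mathbf B$ shows that, given $v$, the sum of the last two terms has characteristic function
$$\exp\big(-\tfrac12\mathbb E|u|^2-\tfrac12\tau^2\operatorname{Var}Z(g)\big)+o_P(1)$$
at 1. This exponential is bounded away from zero. Apply the first case to $v+\sqrt\tau g$ and divide. ∎

## 3. The loop equation

Let $f$ be smooth and Lipschitz, and put
$$D_\mu(g)=\iint\frac{g(x)-g(y)}{x-y}\,d\mu(x)\,d\mu(y),$$
with integrand $g'(x)$ on the diagonal. For compactly supported $\mu\in\mathcal M$, set
$$s=s(\mu),\qquad a=\mu(xf')/s,\qquad c=1/s+2a.$$
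Call $\mu$ *$f$-stationary* if $\Lambda(a)<\infty$ and
$$s=s_a,\qquad D_\mu(g)=\operatorname{Cov}_\mu(g,\,cx-2f')\quad\text{for all }g\in C^1.\tag{4}$$

**Proposition 5.** Assume (R). Under $\mathbb G$, the distance from $L_H$ to the set of $f$-stationary measures supported in $[-M,M]$ tends to 0 in probability. In particular, this set is nonempty.

### Three rows

Let $A$ be the minor of $H$ with indices $1,2,3$ removed. The remaining variables are $x_{12},x_{13},x_{23}$ and three vectors $v_1,v_2,v_3\in\mathbb R^{n-3}$. Let $\mathbb G^A$ be their conditional law, and put $\mathbb Q^A=P^{\otimes3}\otimes q_A^{\otimes3}$. Then $d\mathbb G^A/d\mathbb Q^A\propto e^R$, where
$$R=n\Big(\operatorname{Tr}f(H)-\sum_{i=1}^3\operatorname{Tr}f(A[v_i])+2\operatorname{Tr}f(A)\Big).$$

By (2), there is $M_1\ge M$ such that $\|H\|\le M_1$ with probability tending to 1 under both laws, uniformly over $\|A\|\le M$. Let $\mathcal T=C_c^\infty(-M_1-2,M_1+2)$. Choose $f_0,\iota\in\mathcal T$ equal to $f$ and to the identity, respectively, on $[-M_1-1,M_1+1]$. Define $R_0$ as $R$ with $f_0$ in place of $f$. Then $R=R_0$ when $\|H\|\le M_1$.

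For $g\in\mathcal T$ and $i\ne j$, write $Y^g_{ij}=\sqrt n\,g(H)_{ij}$.

**Lemma 6.** All moments of $Y^g_{12}$ under $\mathbb G^A$ are bounded uniformly in $n$ and $A$. Every deterministic sequence $A=A_n$ with $\|A_n\|\le M$ has a subsequence along which the following hold under $\mathbb G^A$, for all $g,h\in\mathcal T$.

1. For some compactly supported probability measure $\tilde\mu$, we have $g(H)_{ii}\to\tilde\mu(g)$ in probability for $i=1,2,3$.
2. $\operatorname{Cov}(Y^g_{12}Y^h_{12},\,Y^g_{13}Y^h_{13})\to0$.
3. The limits $k(g,h)=\lim\mathbb G^A(Y^g_{12}Y^h_{12})$ exist. With $s=k(\iota,\iota)>0$ and $a=k(\iota,f_0')/s$, we have $\Lambda(a)<\infty$, $s=s_a$, and
$$D_{\tilde\mu}(g)=(1/s+2a)\,k(g,\iota)-2k(g,f_0').$$

*Proof.* **Step 1: functional calculus.** We use the Helffer–Sjöstrand formula. Fix an even smooth cutoff $\chi_0$, supported in $(-1,1)$ and equal to 1 near 0. For an integer $p$, put
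$$\tilde g(x+iy)=\chi_0(y)\sum_{j\le p}g^{(j)}(x)\frac{(iy)^j}{j!},\qquad d\omega_g=-\frac1\pi\,\bar\partial\tilde g\,dx\,dy.$$
With $\eta=|\operatorname{Im}z|$, the density of $\omega_g$ is $O(\eta^p)$, and
$$g(\lambda)=\int\frac{d\omega_g(z)}{z-\lambda},\qquad\int u'\,d\omega_g=-\int u\,d\omega_{g'}.\tag{5}$$
The second identity is integration by parts in $x$, for $u$ holomorphic off the real axis.

For $g\in\mathcal T$, the measure $\omega_g$ lives on $\mathcal D=\{|\operatorname{Re}z|<M_1+2,\ 0<\eta<1\}$. We take $p$ large enough to absorb the finitely many powers of $1/\eta$ below.

**Step 2: the Gram matrix.** The upper left $3\times3$ block of $(z-H)^{-1}$ is $S(z)^{-1}$, where the Schur complement $S$ has entries
$$S_i:=S_{ii}=z-n^{-1}v_i^{\mathsf T}(z-A)^{-1}v_i,\qquad S_{ij}=-n^{-1/2}w_{ij},$$
$$w_{ij}=x_{ij}+\zeta_{ij},\qquad\zeta_{ij}(z)=n^{-1/2}v_i^{\mathsf T}(z-A)^{-1}v_j.$$
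We have $|S_i|\ge\eta$ and $\|S^{-1}\|\le1/\eta$.

Given all entries outside row $i$, the variable $w_{ij}$ is linear in that row. So by (2), under both laws, $w_{ij},w_{ij}',S_i,S_i'$ have every $L^q$ norm at most $C_q\eta^{-2}$ on $\mathcal D$, uniformly in $n$ and $A$.

Put $\Delta=\det S/(S_1S_2S_3)$. Since $\det(z-H)=\det(z-A)\det S$ and $\det(z-A[v_i])=\det(z-A)S_i$, formula (5) gives $R_0=n\int(\Delta'/\Delta)\,d\omega_{f_0}$. Moreover,
$$n(\Delta-1)=-\sum_{i<j}\frac{w_{ij}^2}{S_iS_j}-\frac{2w_{12}w_{13}w_{23}}{\sqrt n\,S_1S_2S_3},\qquad\frac1\Delta=S_1S_2S_3\det(S^{-1}).$$
Let $S_0$ be the diagonal part of $S$ and put $F=S_0-S$. Then
$$S^{-1}=S_0^{-1}+S_0^{-1}FS_0^{-1}+S_0^{-1}FS^{-1}FS_0^{-1}.$$
These identities give, in every $L^q$ and under both laws,
$$R_0=-\sum_{i<j}\int\Big(\frac{w_{ij}^2}{S_iS_j}\Big)'d\omega_{f_0}+O(n^{-1/2}),\qquad Y^g_{ij}=\int\frac{w_{ij}}{S_iS_j}\,d\omega_g+O(n^{-1/2}).\tag{6}$$
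They also give $(z-H)^{-1}_{ii}=1/S_i+O(1/n)$ for fixed $z$. This proves the moment bound. It also shows that $R$ is tight under both laws when $\|A\|\le M$.

**Step 3: the limit under $\mathbb Q^A$.** By (2), $S_i$ and $S_i'$ differ from their means by $O(\eta^{-2}n^{-1/2})$ in $L^2$. By Montel's theorem, we may assume that $1/\mathbb Q^A(S_i)$ converges locally uniformly off $\mathbb R$ to a function $m$ with $|m|\le1/\eta$.

Let $\mathcal H$ be the real Hilbert space of holomorphic functions $u$ on $\mathcal D$ with $u(\bar z)=\overline{u(z)}$ and $\int_{\mathcal D}(|u|^2+|u'|^2)\eta^4<\infty$. The real forms
$$\mathcal B(u,u_1)=-\int(m^2uu_1)'\,d\omega_{f_0},\qquad y_g(u)=\int m^2u\,d\omega_g$$
are bounded on $\mathcal H$. By (6) and dominated convergence,
$$R=\sum_{i<j}\mathcal B(w_{ij},w_{ij})+o_P(1),\quad Y^g_{ij}=y_g(w_{ij})+o_P(1),\quad(z-H)^{-1}_{ii}=m(z)+o_P(1).\tag{7}$$
The last relation shows that $m(z)=\int(z-x)^{-1}d\tilde\mu(x)$ for a probability measure $\tilde\mu$ on $[-M_1,M_1]$. By (5),
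$$y_g(1)=D_{\tilde\mu}(g),\qquad\mathcal B(1,u)=y_{f_0'}(u).\tag{8}$$

The functions $r_\lambda(z)=(z-\lambda)^{-1}$, $|\lambda|\le M$, form a compact subset of $\mathcal H$. For $e\in\mathcal H$,
$$\langle e,\zeta_{ij}\rangle=n^{-1/2}v_i^{\mathsf T}h_e(A)v_j,\qquad h_e(\lambda)=\langle e,r_\lambda\rangle.$$
This has second moment at most $\kappa^{-2}n^{-1}\operatorname{Tr}h_e(A)^2$. Hence $\mathbb Q^A\|\Pi\zeta_{ij}\|^2\le\kappa^{-2}\sup_{|\lambda|\le M}\|\Pi r_\lambda\|^2$ for every orthogonal projection $\Pi$. So the $\zeta_{ij}$ are tight in $\mathcal H$.

They are uncorrelated and identically distributed. By Lemma 4, along a subsequence they converge jointly to three independent copies of a centred Gaussian law $\Gamma$. Thus the three pairs $(x_{ij},\zeta_{ij})$ converge to independent samples of $P\otimes\Gamma$. Jointly with them, $R$ converges to $R_\infty=\sum_{i<j}\mathcal B(w_{ij},w_{ij})$.

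**Step 4: transfer to $\mathbb G^A$.** Put $Z_n=\mathbb Q^A(e^R)$. For a bounded continuous function $\varphi$ of the three pairs and $\chi\in C_c(\mathbb R;[0,1])$,
$$Z_n\,\mathbb G^A(\varphi\,\chi(R))\to\mathbb E[\varphi\,\chi(R_\infty)e^{R_\infty}].$$
By tightness under $\mathbb G^A$, the number $\mathbb G^A(\chi(R))$ is uniformly close to 1 when $\chi=1$ on a large interval. Hence $Z_n\to\mathbb Ee^{R_\infty}\in(0,\infty)$, and the limit law under $\mathbb G^A$ is the previous limit tilted by $e^{R_\infty}$.

For any event $E$ and any $t$, we have $\mathbb G^A(E)\le\mathbb G^A(R>t)+e^t\mathbb Q^A(E)/Z_n$. So (7) also holds under $\mathbb G^A$.

The tilt factorizes over the three pairs. They therefore remain independent in the limit, and by (8) each has law proportional to
$$\exp\big(x^2y_{f_0'}(1)+2x\,y_{f_0'}(\zeta)\big)\;P(dx)\;e^{\mathcal B(\zeta,\zeta)}\Gamma(d\zeta).\tag{9}$$
With the moment bound, this proves assertions 1 and 2. It also shows that $k(g,h)=\mathbb E[y_g(w)y_h(w)]$ under (9), where $w=x+\zeta$. Since $Y^\iota_{12}=x_{12}$ with high probability, $y_\iota(w)=x$ almost surely.

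**Step 5: a Gaussian computation.** The measure (9) is finite and $\Gamma$ is even, so $e^{\mathcal B(\zeta,\zeta)}\Gamma$ is finite. Diagonalizing the quadratic form in independent Gaussian coordinates shows that its normalization is a centred Gaussian law. Let $C(g,h)$ be the covariance of $y_g(\zeta)$ and $y_h(\zeta)$ under that law. Put
$$\ell(g)=D_{\tilde\mu}(g)+2C(g,f_0').$$

Integrating out $\zeta$ in (9) shows that $x\sim P_a$ with $a=\ell(f_0')$. Given $x$, the variables $y_g(w)$ have means $x\ell(g)$ and covariance $C$. Hence
$$s=s_a,\qquad k(g,\iota)=s\,\ell(g),\qquad k(g,f_0')=C(g,f_0')+as\,\ell(g).$$
Substituting into $D_{\tilde\mu}(g)=\ell(g)-2C(g,f_0')$ proves assertion 3. ∎

### Proof of Proposition 5

Expectations here are under $\mathbb G$. By the subsequence principle, Lemma 6 shows that the conditional second moment of $g(H)_{11}-g(H)_{22}$ tends to 0 uniformly over $\|A\|\le M$. The same holds for the conditional covariance in assertion 2. By (3) and exchangeability,
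$$\mathbb E\big(g(H)_{11}-L_H(g)\big)^2\le\tfrac12\mathbb E\big(g(H)_{11}-g(H)_{22}\big)^2\to0.$$

Put $T_j=Y^g_{1j}Y^h_{1j}$ and $t=\operatorname{Cov}_{L_H}(g,h)$. Then, in $L^2$,
$$\frac1n\sum_{j\ne1}T_j=(gh)(H)_{11}-g(H)_{11}h(H)_{11}=t+o(1).$$
Exchangeability gives $\mathbb ET_2T_3=\mathbb Et^2+o(1)$ and $\mathbb ET_2t=\mathbb Et^2+o(1)$.

By interlacing, $t=\operatorname{Cov}_{L_A}(g,h)+O(1/n)$. By assertion 2, $\mathbb E(\mathbb E[T_2\mid A]^2)=\mathbb ET_2T_3+o(1)$. Expanding the square gives the first of the two $L^2$ limits
$$\mathbb E[T_2\mid A]-\operatorname{Cov}_{L_A}(g,h)\to0,\qquad\mathbb E[g(H)_{11}\mid A]-L_A(g)\to0.\tag{10}$$
The second follows from the first display and interlacing.

Suppose the proposition fails. Take a countable $C^1$-dense subset of $\mathcal T$ containing $\iota$ and $f_0'$. Along a subsequence we can choose deterministic traceless $A_n$ with $\|A_n\|\le M$, such that (10) holds on this subset and $L_{A_n}$ converges to a non-stationary $\mu$. In Lemma 6, (10) forces $\tilde\mu=\mu$, and $k=\operatorname{Cov}_\mu$ on the subset. Assertion 3 then gives (4), a contradiction. ∎

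## 4. From the loop equation to the free energy

The first lemma uses the displacement convexity of logarithmic energy, as in [17].

**Lemma 7.** An $f$-stationary measure $\mu$ has no atoms, and $\Sigma(\mu)>-\infty$. If $T$ is the nondecreasing map sending $\mu$ to $\nu\in\mathcal M$, then
$$\Sigma(\nu)-\Sigma(\mu)\le\int(cx-2f'(x))(T(x)-x)\,d\mu.\tag{11}$$

*Proof.* For smooth nondecreasing $g$ with values in $[0,1]$, (4) gives $\mu(\{x\})^2g'(x)\le C$. So there are no atoms.

Truncate and mollify $T$, and apply Fatou's lemma in (4). This gives $D_\mu(T)\le\int(cx-2f')T\,d\mu$. Also $1=\int(cx-2f')x\,d\mu$. Now integrate
$$\log|T(x)-T(y)|\le\log|x-y|+\frac{T(x)-T(y)}{x-y}-1.$$
This proves (11), and the choice $\nu=\sigma$ shows that $\Sigma(\mu)$ is finite. ∎

**Lemma 8.** Suppose that for each $t\in[0,1]$, (R) holds for $tf$ and every $tf$-stationary measure maximizes $\nu(tf)-I(\nu)$. Then
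$$n^{-2}\log\mathbb Ee^{n\operatorname{Tr}f(H)}\to\sup_{\nu\in\mathcal M}\{\nu(f)-I(\nu)\}.$$

*Proof.* Let $p_n(t)$ and $p(t)$ be the two sides with $tf$ in place of $f$. The function $p$ is finite, convex and lower semicontinuous on $[0,1]$, hence continuous. Also $p(0)=0$.

Wherever $p$ is differentiable, every maximizer $\mu$ has $\mu(f)=p'(t)$. The derivative $p_n'(t)$ is the tilted mean of $L_H(f)$, and this variable is bounded in $L^2$ by (2). So Proposition 5 and (3) give $p_n'\to p'$ almost everywhere. The $p_n'$ are monotone and bounded at the endpoints, so we may integrate. ∎

## 5. Proof of Theorem 1

### 5.1 Two consequences of log-concavity

Let $P$ have an even log-concave density $\varrho$, and let $a<0$. The function
$$(u,v)\mapsto e^u\varrho(e^u)\exp(ae^{v+2u})$$
is log-concave. By Prékopa's theorem, $v\mapsto\Lambda(ae^v)$ is concave. With $s=s_a$, its tangent line at 0 gives $\Lambda(as/s')\le\Lambda(a)+as\log(s/s')$. Testing the supremum defining $J(s')$ at $as/s'$ yields
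$$J(s')\ge J(s)+as\log(s'/s)\qquad(s'>0).\tag{12}$$
This holds trivially for $a=0$.

Put $\Theta(s)=J(s)+\frac12\log s$, so that $I=\frac12\Theta-\frac18-\frac12\Sigma$. When $P$ has variance 1, $\Theta$ has three properties.

- It is finite and continuous on $(0,1]$, because $s_a$ covers this interval for $a\le0$.
- It is nondecreasing. On $(0,1]$, use (12) and $1+2as_a\ge0$, which holds because $P_a$ is $2|a|$-strongly log-concave. On $[1,\infty)$, $J$ is nondecreasing.
- It is bounded below, because $J(s)\ge-\frac12-\Lambda(-\frac1{2s})\ge-\frac12-\log(\varrho(0)\sqrt{2\pi s})$.

Next, the function $Y\mapsto\mathbb Ee^{-n\operatorname{Tr}V(H+Y)}$ on symmetric matrices is log-concave, by Prékopa's theorem. It is invariant under conjugation by signed permutations. Averaging $Y$ over this group gives
$$\mathbb Ee^{-n\operatorname{Tr}V(H+Y)}\le\mathbb Ee^{-n\operatorname{Tr}V(H+n^{-1}(\operatorname{Tr}Y)\mathrm{Id})}.\tag{13}$$

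### 5.2 Strongly log-concave P and Lipschitz V

By uniform approximation we may take $f=-V$ smooth. Condition (R) holds with $\tau=0$ and with $\kappa$ depending only on $P$.

Let $\mu$ be $f$-stationary. Since $f'$ is nonincreasing, $a\le0$. Also $s_a\le1/(\kappa-2a)$, so $c>0$. For $c'>0$ define
$$W(c')=\sup_{\nu\in\mathcal M}\big\{\nu(f)+\tfrac12\Sigma(\nu)-\tfrac{c'}4s(\nu)\big\}.$$
By (11) and the concavity of $f-cx^2/4$, the measure $\mu$ attains $W(c)$.

Suppose first that the entry law is $N(0,1/c')$. Then $s=s_a$ forces $c=c'$, and
$$I(\nu)=\tfrac{c'}4s(\nu)-\tfrac12\Sigma(\nu)-\tfrac14\log c'-\tfrac38.$$
So Lemma 8 applies, and the limiting free energy is $W(c')+\frac14\log c'+\frac38$.

In this Gaussian model, the tilted law of $x=(x_{ij})_{i<j}$ is centred and $c'$-strongly log-concave. The improved Poincaré inequality [8] gives $\operatorname{Var}|x|^2\le(2/c')\,\mathbb E|x|^2$. This says exactly that
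$$\log\int e^{n\operatorname{Tr}f(H)-c'|x|^2/2}\,dx$$
is concave in $\log c'$. Hence $W$ is concave in $\log c'$.

Return to general $P$. The function $c'\mapsto\mu(f)+\frac12\Sigma(\mu)-c's/4$ lies below $W$ and touches it at $c$. Concavity in $\log c'$ therefore gives
$$W(c')\le W(c)-\tfrac{cs}4\log(c'/c).$$
For $\nu\in\mathcal M$ with variance $s'$, take $c'=cs/s'$. Then
$$\nu(f)+\tfrac12\Sigma(\nu)\le\mu(f)+\tfrac12\Sigma(\mu)+\tfrac{cs}4\log(s'/s).$$
Since $cs=1+2as$, (12) bounds the last term by $\frac12(\Theta(s')-\Theta(s))$. Thus $\mu$ maximizes $\nu(f)-I(\nu)$. The same holds for each $tf$, and Lemma 8 completes this case.

### 5.3 Strongly log-concave P and general V

By scaling, assume that $P$ has variance 1. Since $\operatorname{Tr}H=0$, we may subtract an affine function and assume $V\ge V(0)=0$. Let $e(V)=\inf\{\nu(V)+I(\nu)\}$. It is finite, as a narrow semicircle law shows. Contracting a measure to variance 1 increases neither term, so we may restrict to $s(\nu)\le1$.

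**Upper bound.** Take Lipschitz convex functions $0\le V_k\uparrow V$. It suffices to show that $\lim e(V_k)\ge e(V)$.

Take near-minimizers $\nu_k$ of variance at most 1, and a weak limit $\nu$ along a subsequence. It has mean zero. Since $\Theta$ is bounded below, so is $\Sigma(\nu_k)$. Upper semicontinuity gives $\Sigma(\nu)>-\infty$, so $\nu\in\mathcal M$. The properties of $\Theta$ give $I(\nu)\le\liminf I(\nu_k)$. Finally, $\nu(V_j)\le\liminf\nu_k(V_k)$ for each $j$. Let $j\to\infty$.

**Lower bound.** We may restrict to $\nu$ compactly supported in the interior of $\{V<\infty\}$. To see this, condition a given $\nu$ of finite cost on $[-k,k]$, subtract the new mean $m_k\to0$, and dilate by $\lambda<1$. Use
$$V(\lambda(x-m_k))\le\lambda V(x)+(1-\lambda)V\Big(\frac{-\lambda m_k}{1-\lambda}\Big),$$
and let $k\to\infty$ and then $\lambda\uparrow1$. The values of $I$ converge, by dominated convergence and the continuity of $J$ on $(0,1]$.

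So let $\operatorname{supp}\nu\subset[\alpha,\beta]$, with $[\alpha-2\varepsilon,\beta+2\varepsilon]$ inside that interior. Let $\tilde V\ge0$ be Lipschitz, convex and equal to $V$ on the larger interval. Put $e_\nu=\nu(V)+I(\nu)$, and fix a small $\delta>0$.

Apply Section 5.2 and (3) to $U=\tilde V+k\operatorname{dist}(\cdot,[\alpha,\beta])$. This gives
$$\mathbb E[e^{-n\operatorname{Tr}U(H)};\|H\|\le M]\ge e^{-n^2(e_\nu+o(1))},$$
with $M$ independent of $k$. Let $\mathcal E$ be the event that $\|H\|\le M$ and at most $\delta n$ eigenvalues lie outside $[\alpha-\varepsilon,\beta+\varepsilon]$. Matrices with more outliers contribute at most $e^{-k\varepsilon\delta n^2}$. Taking $k$ large gives
$$\mathbb E[e^{-n\operatorname{Tr}\tilde V(H)};\mathcal E]\ge e^{-n^2(e_\nu+o(1))}.\tag{14}$$

The symmetric matrices of rank at most $\delta n$ and norm at most $M$ have a $\delta$-net in operator norm of size $e^{C\delta\log(1/\delta)n^2}$. Indeed, write each as a product of two rectangular factors and use volumetric nets for the factors. Subtract the normalized trace from each net point. We obtain a set $\mathcal N$ of traceless matrices that approximates the same class within $(M+1)\delta<\varepsilon$.

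For $H\in\mathcal E$, let $Y$ be the spectral part of $H$ belonging to the outliers. Choose $Y_0\in\mathcal N$ near $Y$. In $H-Y$ the outliers are replaced by 0, so Weyl's inequality gives
$$\operatorname{Tr}V(H-Y_0)\le\operatorname{Tr}\tilde V(H)+C\delta n.$$
Sum over $\mathcal N$ and use (13). The left side of (14) is then at most $e^{C\delta n^2}|\mathcal N|\,\mathbb Ee^{-n\operatorname{Tr}V(H)}$. Let $n\to\infty$ and then $\delta\to0$.

### 5.4 General log-concave P

Tilt by $e^{-n\operatorname{Tr}V(H)}$. By Prékopa's theorem, the density of $x_{12}$ relative to $P$ is even and log-concave. It is therefore nonincreasing in $|x_{12}|$, so the tilted mean of $x_{12}^2$ is at most 1. Jensen's inequality gives, for $\kappa>0$,
$$e^{-\kappa n^2/2}\,\mathbb Ee^{-n\operatorname{Tr}V(H)}\le\mathbb Ee^{-n\operatorname{Tr}V(H)-\kappa\sum_{i<j}x_{ij}^2}\le\mathbb Ee^{-n\operatorname{Tr}V(H)}.$$
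The law $P_{-\kappa}$ is strongly log-concave, and its function $J$ is $J(s)+\kappa s+\Lambda(-\kappa)$. By Section 5.3, the middle term has exponential rate $-\inf\{\nu(V)+I(\nu)+\kappa s(\nu)/2\}$. Let $\kappa\downarrow0$. ∎

## 6. Proof of Theorem 2

For $r\le0$ the probability is zero, since $\operatorname{Tr}H=0$. For $r>0$, Theorem 1 reduces the problem to minimizing $I$ over measures supported in $(-\infty,r]$. For $r\ge2$ the minimum is 0. Let $0<r<2$.

For $t\in[0,\frac12]$, put $\rho=r/(2-2t)$. Let $\nu_t$ be the law of $x=2\rho(\cos\phi-t)$, where $\phi\in[0,\pi]$ has density
$$\pi^{-1}\big[2t(1+\cos\phi)+(1-2t)(1-\cos2\phi)\big].$$
This law has mean zero, right endpoint $r$, and variance $\rho^2(1+2t-4t^2)$.

Use the expansion $\log|2\cos\phi-2\cos\phi'|=-\sum_{j\ge1}\frac2j\cos j\phi\cos j\phi'$. On the support of $\nu_t$, the potential $U(x)=\int\log|x-y|\,d\nu_t(y)$ equals
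$$Q(x)=\log\rho-2t\cos\phi+(\tfrac12-t)\cos2\phi.$$
This is a quadratic polynomial in $x$, and it is affine for $t=\frac12$. Integrating gives $\Sigma(\nu_t)=\log\rho-2t^2-(\frac12-t)^2$. So $I(\nu_t)$ is the expression minimized in $\Phi(r)$.

To the left of the support, at $x=-2\rho(\cosh u+t)$ with $u\ge0$, the analogous expansion gives $U=\log\rho+u+2te^{-u}+(\frac12-t)e^{-2u}$. Hence
$$Q-U=2t\sinh u+(\tfrac12-t)\sinh2u-u\ge0.$$
For $\nu\in\mathcal M$ supported in $(-\infty,r]$, the concavity of $\Sigma$ now gives
$$\Sigma(\nu)\le2\nu(U)-\Sigma(\nu_t)\le2\nu(Q)-\Sigma(\nu_t).$$
There are three cases.

- If $s(\nu)\in[r^2/4,r^2]$, choose $t$ with $s(\nu_t)=s(\nu)$. Then $\nu(Q)=\Sigma(\nu_t)$, so $I(\nu)\ge I(\nu_t)$.
- If $s(\nu)>r^2$, take $t=\frac12$. Then $\Sigma(\nu)\le\Sigma(\nu_{1/2})$, and $\Theta$ is nondecreasing. So $I(\nu)\ge I(\nu_{1/2})$.
- If $s(\nu)<r^2/4$, then $I(\nu)\ge\frac12J(r^2/4)=I(\nu_0)$.

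This proves the first claim. By Prékopa's theorem $\Phi$ is convex, hence continuous on $(0,\infty)$. Also $\Phi(0+)=\infty$, because $J(0+)=\infty$.

Now add the diagonal. For the lower bound, require $\xi_i\le-y\sqrt n$ for all $i$, and $\lambda_{\max}(H)\le r+y$.

For the upper bound, put $y_n=-n^{-3/2}\sum_i\xi_i$. By (13), the conditional probability given the diagonal is at most $\mathbb P(\lambda_{\max}(H)\le r+y_n\mid y_n)$. We may assume $b>0$. The tail assumption gives $\log\mathbb Ee^{\theta\xi_1}\le(\frac1{4b}+o(1))\theta^2$ as $|\theta|\to\infty$. Chernoff's bound then gives
$$\limsup n^{-2}\log\mathbb P(y_n\ge y)\le-by^2\qquad(y>0).$$
Split the range of $y_n$ into $(-\infty,\varepsilon]$, finitely many intervals of length $\varepsilon$, and a half-line on which $r+y_n\ge2$. Let $\varepsilon\to0$, using the lower semicontinuity of $\Phi$. ∎

## 7. Proof of Theorem 3

### 7.1 Condition (R)

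The next lemma uses the decomposition of Bauerschmidt and Bodineau [4].

**Lemma 9.** Let $P_1,\dots,P_d$ be any laws on $[-K,K]$, with $d\le n$. Let $\pi\propto e^{v^{\mathsf T}Bv}\bigotimes P_j$, where $B$ is symmetric and $\|B\|\le1/(8K^2)$. For $|u|\le1$ and symmetric $U$ with $\|U\|\le1$, the variables $\langle u,v\rangle$ and $n^{-1/2}v^{\mathsf T}Uv$ are sub-Gaussian about their means under $\pi$. The constant depends only on $K$.

*Proof.* Absorb a multiple of $|v|^2$ into the $P_j$. We may then assume $B=F^2/2$, with $F$ symmetric and $\|F\|^2\le1/(2K^2)$.

Let $\psi_j$ be the log-Laplace transform of $P_j$. Gaussian linearization writes $\pi$ as a mixture of product laws with external field $h=Fy$, where $y$ has density proportional to
$$\exp\Big(-\tfrac12|y|^2+\sum_j\psi_j((Fy)_j)\Big).$$
Since $\psi_j''\le K^2$, this density is $\frac12$-strongly log-concave.

Both variables are differences of convex $C(K)$-Lipschitz functions on the cube. So Talagrand's inequality applies conditionally on $y$. With $m_j=\psi_j'(h_j)$, the conditional means are
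$$\langle u,m\rangle\qquad\text{and}\qquad n^{-1/2}\Big(m^{\mathsf T}Um+\sum_jU_{jj}\psi_j''(h_j)\Big).$$
The first three derivatives of $\psi_j$ are bounded in terms of $K$. So these means are $C(K)$-Lipschitz in $y$, and they are sub-Gaussian too. ∎

We claim that for small $\varepsilon_0$, every law $\tilde q\propto e^{n\operatorname{Tr}f(A[v])}\bigotimes P_j$, with arbitrary $P_j$ on $[-K,K]$, satisfies
$$\operatorname{Cov}(\tilde q)\preceq C_0(K)\,\mathrm{Id}.\tag{15}$$

Let $(\lambda_j,e_j)$ be the eigenpairs of $A$. Put $\rho_j(v)=\langle v,e_j\rangle^2/n$. The vector $\rho(v)$ lies in the simplex $\{\rho\ge0:\sum\rho_j\le K^2\}$. By (5),
$$\operatorname{Tr}f(A[v])-\operatorname{Tr}f(A)=\Psi(\rho(v)),$$
where
$$\Psi(\rho)=-\int\log S_\rho\,d\omega_{f'},\qquad S_\rho(z)=z-\sum_j\frac{\rho_j}{z-\lambda_j}.$$
Here we take $p=4$, so that $\varepsilon:=\int\eta^{-4}\,d|\omega_{f'}|\le C\|f\|_*$. On the simplex, $|\operatorname{Im}S_\rho|\ge\eta$, and hence $|\partial_j\Psi|\le\varepsilon$.

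Define $\pi_\rho\propto\exp(n\nabla\Psi(\rho)\cdot\rho(v))\bigotimes P_j$. For small $\varepsilon$, these laws satisfy Lemma 9. By Brouwer's theorem there is $\rho_*$ equal to the mean of $\rho(v)$ under $\pi:=\pi_{\rho_*}$.

Then $d\tilde q/d\pi\propto e^{\mathcal R}$, where Taylor's formula gives
$$|\mathcal R|\le\tfrac12\int|\gamma(z)|^2\eta^{-4}\,d|\omega_{f'}|,\qquad\gamma(z)=\eta\sqrt n\,\big(S_{\rho(v)}(z)-S_{\rho_*}(z)\big).$$
By the choice of $\rho_*$, each $\gamma(z)$ is centred under $\pi$. By Lemma 9, its real and imaginary parts are uniformly sub-Gaussian. For small $\varepsilon$, Jensen's inequality gives
$$\pi(e^{2|\mathcal R|})\le\sup_z\pi(e^{\varepsilon|\gamma(z)|^2})\le2.$$
Thus $\|d\tilde q/d\pi\|_{L^2(\pi)}\le2$. Cauchy–Schwarz and the fourth moment bound from Lemma 9 now give (15).

Finally, let $v\sim q_A$ and $y=v+\sqrt\tau g$. The negative log-density of $y$ has Hessian $\tau^{-1}\mathrm{Id}-\tau^{-2}\operatorname{Cov}(v\mid y)$. The conditional law of $v$ has the form $\tilde q$. So (R) holds with $\tau=2C_0$ and $\kappa=1/(2\tau)$.

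### 7.2 Part (a)

Let $\mu$ be $f$-stationary, and put $\delta=\|f''\|_\infty\le\varepsilon_0$. Then $|a|\le\delta$. Since $\Lambda''\le K^4/4$, we have $s,c\in[\frac12,2]$ for small $\varepsilon_0$. The same bound gives
$$J(s')\ge J(s)+a(s'-s)+2K^{-4}(s'-s)^2.$$

Let $\nu\in\mathcal M$ have variance $s'=\lambda^2s$, with $\lambda>0$. Write its monotone map from $\mu$ as $\lambda T_0$. Put $e=\|T_0-x\|_{L^2(\mu)}$ and $u=(\lambda-1)\sqrt s$. Since $T_0$ preserves the variance, $\int x(T_0-x)\,d\mu=-e^2/2$. Also $(s'-s)^2\ge su^2$.

Apply (11) to $T_0$, and use the dilation invariance of the bracket in (1). This gives
$$I(\nu)-I(\mu)\ge\tfrac a2(s'-s)+K^{-4}su^2+\tfrac c4e^2+\int f'\,(T_0-x)\,d\mu.$$
Since $T_0-x$ has mean zero, $|\int f'(T_0-x)\,d\mu|\le\delta\sqrt s\,e$. Taylor's formula therefore gives
$$\nu(f)-\mu(f)\le\int f'\,(T_0-x)\,d\mu+(\lambda-1)as+\delta|u|e+\tfrac\delta2(e+|u|)^2.$$
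Subtract, using $(\lambda-1)as-\frac a2(s'-s)=-\frac a2u^2$:
$$[\nu(f)-I(\nu)]-[\mu(f)-I(\mu)]\le2\delta(e^2+u^2)-\frac{u^2}{2K^4}-\frac{e^2}8.$$
For small $\varepsilon_0$ this is negative unless $\nu=\mu$. So the stationary measure, which exists by Proposition 5, is unique and is the unique maximizer. Lemma 8 proves (a).

### 7.3 Parts (b) and (c)

By Proposition 5, $L_H\to\mu_f$ in probability under $\mathbb G$. Undoing the tilt and using (a) proves the limit in (b).

Let $\mu=T_\#\sigma$ be as stated in (b), and put $F(x,y)=(x-y)/(T(x)-T(y))$. Define $u$ on $\operatorname{supp}\mu$ by
$$u(T(x))=2\,\mathrm{p.v.}\!\int\frac{d\sigma(y)}{T(x)-T(y)}=\frac x{T'(x)}+2\int\frac{F(x,y)-F(x,x)}{x-y}\,d\sigma(y).$$
Then $u$ is smooth and $C^5$-close to the identity, and $D_\mu(g)=\mu(gu)$. Choose $f\in C_c^\infty$ with $\|f\|_*\le\varepsilon_0$ and $2f'=x-u$ on $\operatorname{supp}\mu$. Since $\mu(u)=0$ and $\mu(xu)=1=s(\mu)$, we get $a=0$ and $c=1$, and (4) holds. So $\mu=\mu_f$.

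For (c), let $p(t)$ be the limit in (a) for $f=th$, with $|t|\le t_0:=\varepsilon_0/\|h\|_*$. The measures $\mu_{th}$ are supported in a fixed interval, and (4) passes to weak limits. By uniqueness, they depend continuously on $t$. Hence $p$ is $C^1$, with $p'(t)=\mu_{th}(h)$.

If $p'(t_0)=p'(0)$, then $p$ is linear on $[0,t_0]$, so $\mu_{t_0h}=\sigma$. Since $D_\sigma(g)=\sigma(xg)$, (4) would make $h'$ affine on $[-2,2]$. This is excluded, so $p'(t_0)>\sigma(h)$.

Given $y\in(\sigma(h),p'(t_0))$, choose $t>0$ with $p'(t)=y$. Chernoff's inequality gives
$$\limsup n^{-2}\log\mathbb P(L_H(h)\ge y)\le p(t)-ty=-I(\mu_{th}).$$
For the matching lower bound, apply (b) at parameters $t'$ with $p'(t')\downarrow y$. Finally, every $\nu$ with $\nu(h)\ge y$ has $I(\nu)\ge t\nu(h)-p(t)\ge I(\mu_{th})$. ∎
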